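# Local Differential Privacy Is Equivalent to Gaussian Linear Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the local model of differential privacy, an analyst may question the users repeatedly and in any order. Optimal mechanisms are known for particular utilities and estimation problems, but there has been no general description of what such a protocol can learn: the classical equivalence with statistical queries fails under full interaction. We give such a description. For $\varepsilon\le1$, private interaction with $n$ users is equivalent to making adaptive linear queries to the data distribution, in standard Gaussian noise, with a total squared weight of about $n\varepsilon^2$ on each symbol of the alphabet. Each model reproduces the entire transcript of the other in total variation. The loss is a constant factor in one direction and a polylogarithmic factor in the other, and it is constant in both as $\varepsilon\to0$. Consequently, one explicit family of staircase mechanisms is nearly optimal among all interactive protocols for every statistical problem with bounded loss. For two-party problems, we show that the sample complexity is, up to constants, the external information complexity divided by $\varepsilon^2$.

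## 1 Introduction

An analyst who collects data under local privacy must decide how each record is randomized and how the conversation is conducted. She can ask each user once, or she can return to the same users with questions that depend on what everyone has said. The best choice seems to depend on the task, and most of the theory has been built one task at a time.

Kairouz, Oh and Viswanath (2016) found structure common to many tasks. For a single mechanism, and any utility that is a sum of sublinear functions, some optimal mechanism is a *staircase*: each of its likelihood ratios is $e^{-\varepsilon}$, $1$ or $e^\varepsilon$. They also showed that privacy turns $n$ samples into $n\varepsilon^2$ in binary hypothesis testing. We ask the corresponding questions for whole protocols and arbitrary tasks. What can $n$ users reveal about their distribution, and is one kind of mechanism good for every purpose?

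### 1.1 Interactive local differential privacy

Let $\mathcal X$ be an alphabet of size $k$. There are $n$ users, whose data $X_1,\dots,X_n$ are drawn independently from an unknown member $P$ of a family $\mathcal P$. We write $\langle f,P\rangle=\sum_x f(x)P(x)$.

A *protocol* first draws public coins. Given the coins, it is a finite binary tree. At each internal node a designated user broadcasts a bit, whose law depends on the node and on her datum. Persistent private coins add nothing, since a user can redraw them from their conditional law before each message. The *transcript* consists of the public coins and the bits.

The protocol is *$\varepsilon$-locally private* if, for every value of the public coins, changing one datum changes the probability of each transcript by a factor of at most $e^\varepsilon$. This is the *fully interactive* model. In the more restrictive *sequential* model, the analyst never returns to a user.

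### 1.2 Comparing protocols for all utilities at once

Following Blackwell (1953) and Le Cam (1986), we compare protocols without fixing a utility. One protocol *simulates* another *with error $\gamma$ on $\mathcal P$* if a randomized function of its transcript is, for every $P\in\mathcal P$, within total variation distance $\gamma$ of the transcript of the other. The function may not depend on $P$.

A *statistical problem* consists of $\mathcal P$ and a loss with values in $[0,1]$, which depends on $P$ and on the analyst's decision. Its *risk* is the largest expected loss over $\mathcal P$. Simulation with error $\gamma$ increases the risk of every problem by at most $\gamma$. We write $N_\varepsilon(\alpha)$ for the least number of users with which an $\varepsilon$-locally private protocol attains risk at most $\alpha$.

### 1.3 Our contributions

We compare private protocols with a model that has no users and no privacy constraint. The analyst chooses functions $f_1,f_2,\dots$ adaptively and observes $\langle f_t,P\rangle$ in standard Gaussian noise. Her only constraint is $\sum_t f_t(x)^2\le B$ for each symbol $x$.

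Theorem 1 shows that every fully interactive protocol is simulated in this model with $B$ equal to $n\varepsilon^2$ times a polylogarithmic factor. The logarithm involves $n$ and the smallest of three quantities: the alphabet size, the size of $\mathcal P$, and the number of bits a user sends. Theorem 2 removes this factor in the high privacy regime. Conversely, Theorem 3 shows that budget $B$ can be realized by $O(1+B/\varepsilon^2)$ users, through an explicit mechanism that we call the *halfspace staircase*.

The halfspace staircase is therefore nearly optimal for all statistical problems, and $n$ and $\varepsilon$ matter essentially only through $n\varepsilon^2$. We also identify the sample complexity of two-party problems with their information complexity, and we extend the equivalence to approximate privacy.

### 1.4 Related work

The closest earlier result is the polynomial equivalence between local privacy and statistical queries, due to Kasiviswanathan et al. (2011). It counts calls to randomizers, so it controls the number of users only for sequential protocols. Joseph, Mao, Neel and Roth (2019) made fully interactive protocols sequential, at a cost proportional to the sum of the privacy parameters of the individual messages. That sum is not bounded in terms of $\varepsilon$. Joseph, Mao and Roth (2020) then showed that full interaction can be exponentially more powerful than statistical queries, and asked what can be learned with it. Our results answer this question up to the logarithmic factors above.

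Other optimality results concern particular classes of problems. Duchi, Jordan and Wainwright (2013) and Duchi and Rogers (2019) obtained minimax rates for several estimation problems. Edmonds, Nikolov and Ullman (2020) characterized the non-interactive estimation of linear queries. Asi, Feldman and Talwar (2022) found optimal mechanisms for mean estimation, Steinberger (2023) developed efficiency theory for regular parametric models, and Ghazi et al. (2026) determined the optimal mechanisms for binary testing at every privacy level.

Several of our ingredients have precedents.

- Charging each data point separately for Gaussian queries is the individual accounting of Feldman and Zrnic (2021). They use it to prove privacy, whereas we show that it captures all of local privacy.
- The halfspace staircase is an adaptive form of the hemisphere mechanism of Duchi, Jordan and Wainwright and of the Gaussian variant of Asi, Feldman and Talwar.
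- Our dyadic updates use the tree of Dwork et al. (2010) and Chan, Shi and Song (2011).
- Replacing a bit by a random walk is a device from interactive compression (Barak et al., 2013; Braverman and Mao, 2015).

The main new step is Lemma 11. It shows that suitably randomized normalizing constants can be reused across many messages without changing the law of the transcript.

### 1.5 Organization

Section 2 states the equivalence and its consequences. Section 3 treats two-party problems, and Section 4 treats approximate privacy. Section 5 lists what remains open. The proofs are in Sections 6 to 8.

## 2 Main Results

We first define the Gaussian model and reduce private protocols to it. We then describe the mechanism that gives the converse, and combine the two directions. Throughout, $0<\varepsilon\le1$ and $0<\gamma\le1/2$. Logarithms are natural, and $C$ denotes a universal constant that may change from line to line. We write $\phi$ and $\Phi$ for the standard normal density and distribution function, and put $\psi=2\Phi-1$.

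### 2.1 Reduction to Gaussian queries

**Definition (Gaussian protocol).** A Gaussian protocol with budget $B$ draws public coins and then makes a number of queries that is bounded given the coins. Query $t$ is a function $f_t:\mathcal X\to\mathbb R$, chosen from the coins and the earlier answers. Its answer is

$$Y_t=\langle f_t,P\rangle+Z_t,$$

where the $Z_t$ are independent standard normal variables. For every sequence of answers, the queries must satisfy

$$\max_{x\in\mathcal X}\ \sum_t f_t(x)^2\le B. \tag{1}$$

The order of the maximum and the sum in (1) matters: queries with disjoint supports do not compete for budget. The likelihood in this model is proportional to

$$\exp\Big(\big\langle\textstyle\sum_t Y_tf_t,\,P\big\rangle-\tfrac12P^{\top}\Sigma P\Big),\qquad \Sigma=\textstyle\sum_t f_tf_t^{\top}.$$

The whole interaction is thus summarized by a vector and a positive semidefinite matrix with diagonal at most $B$.

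We measure the size of the family by

$$\kappa=\min_{\bar P}\ \sup_{P\in\mathcal P}\ \sum_x\frac{P(x)^2}{\bar P(x)},$$

where $\bar P$ ranges over distributions on $\mathcal X$. Taking $\bar P$ uniform, or equal to the average of $\mathcal P$, gives $1\le\kappa\le\min\{k,|\mathcal P|\}$.

**Theorem 1.** *Consider an $\varepsilon$-locally private protocol with $n$ users, each of whom sends at most $T\in[1,\infty]$ bits. Let $\Lambda=\log(2n\min\{\kappa,T\}/\gamma)$. The protocol is simulated with error $\gamma$ on $\mathcal P$ by a Gaussian protocol with budget*

$$B\le C\varepsilon^2(n+\Lambda)\Lambda^3 .$$

The difficulty is that a user who has already spoken is no longer a fresh sample. Her datum has law $qP/\langle q,P\rangle$, where $q$ is the likelihood of her earlier messages. The law of her next message is therefore a *ratio* of two linear functionals of $P$. There are $n$ different denominators, and they change throughout the protocol, so we cannot afford to estimate them accurately. The proof replaces them by noisy values whose errors cancel exactly.

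When privacy is high, the denominators are nearly constant and the logarithms disappear.

**Theorem 2.** *Every $\varepsilon$-locally private protocol with $n$ users is simulated, on all distributions, by a Gaussian protocol with budget $Cn\varepsilon^2$ and error at most $C\varepsilon\sqrt{1+n\varepsilon^2}$.*

### 2.2 Optimality of halfspace staircase mechanisms

Fix a Gaussian protocol with budget $B$. Let $\eta=\tanh(\varepsilon/2)$, and take $n>\pi B/(2\eta^2)$ users.

**Definition (halfspace staircase).** In round $t$ the analyst announces $a_t=f_t\sqrt{\pi/(2n\eta^2)}$, and each user $i$ replies with a real number $y_{i,t}$. Put $q_{i,0}=1$ and

$$q_{i,t}(x)=1+\eta\,\psi\Bigg(\frac{\sum_{s\le t}a_s(x)\,y_{i,s}}{\sqrt{1-\sum_{s\le t}a_s(x)^2}}\Bigg). \tag{2}$$

User $i$ draws $y_{i,t}$ from the density $\phi(y_{i,t})\,q_{i,t}(X_i)/q_{i,t-1}(X_i)$. The analyst gives $n^{-1/2}\sum_i y_{i,t}$ to the Gaussian protocol as the answer to $f_t$.

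By (1), the square root in (2) is positive. To see the staircase, append a last round with $a(x)=(1-\sum_s a_s(x)^2)^{1/2}$. The likelihood of user $i$ becomes $1+\eta\,\mathrm{sign}\big(\sum_s a_s(x)y_{i,s}\big)$. It takes two values, whose ratio is $e^\varepsilon$, according to whether the vector $(a_s(x))_s$ lies in a halfspace.

**Theorem 3.** *The halfspace staircase is $\varepsilon$-locally private and simulates the given Gaussian protocol, on all distributions, with error at most $\varepsilon/2$. This remains true when its messages are suitably rounded to finitely many values. In particular, $1+8B/\varepsilon^2$ users suffice.*

Composing Theorems 1 and 3 gives universal optimality.

**Corollary 4.** *Let $0<\varepsilon'\le1$. In the setting of Theorem 1, the protocol is simulated with error $\gamma+\varepsilon'/2$ by an $\varepsilon'$-locally private halfspace staircase with at most $1+C(\varepsilon/\varepsilon')^2(n+\Lambda)\Lambda^3$ users.*

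Up to this overhead, it suffices to ask all users the same question in each round and to keep only the sum of their replies. Moreover, users can be traded against privacy in either direction at the rate $n\varepsilon^2$.

### 2.3 The effective sample size

For a statistical problem, let $\Gamma(\alpha)$ be the infimum of the budgets with which a Gaussian protocol attains risk at most $\alpha$. This quantity does not involve $\varepsilon$.

**Corollary 5.** *For every statistical problem, with $N=N_\varepsilon(\alpha)\ge1$ and $\Lambda=\log(2N\kappa/\gamma)$,*

$$N_\varepsilon(\alpha+\gamma)\le1+\frac{8\,\Gamma(\alpha)}{\min\{\varepsilon,\gamma\}^2},\qquad \Gamma(\alpha+\gamma)\le C\varepsilon^2(N+\Lambda)\Lambda^3 .$$

*In the high privacy limit,*

$$\frac{\Gamma(\alpha+\gamma)}{C}\le\liminf_{\varepsilon\to0}\varepsilon^2N_\varepsilon(\alpha)\le\limsup_{\varepsilon\to0}\varepsilon^2N_\varepsilon(\alpha)\le2\pi\,\Gamma(\alpha-\gamma).$$

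The first line follows from Theorem 3, used at level $\min\{\varepsilon,\gamma\}$, and from Theorem 1. For the second line, note that the error in Theorem 2 tends to zero when $n\varepsilon^2$ stays bounded, and that $\pi\varepsilon^2/(2\eta^2)\to2\pi$.

Identities for $\Gamma$ now become laws of local privacy. For example, fix $P_*$ and $0<\theta\le1$, and dilute each $P$ to $(1-\theta)P_*+\theta P$. A query $f$ to the diluted distribution is a query $\theta f$ to the original, plus a known shift. Dilution therefore multiplies $\Gamma$ by exactly $\theta^{-2}$, for every problem.

## 3 Information Complexity

In this section we treat the problems that Joseph, Mao and Roth (2020) used for their exponential separation. Alice has an input $a$ and Bob has an input $b$, taken from disjoint finite sets. The loss depends on $(a,b)$ and on a public output. In the associated statistical problem, each user holds a uniformly random element of $\{a,b\}$. Joseph, Mao and Roth showed that the *sequential* sample complexity is of the order of the communication complexity divided by $\varepsilon^2$.

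The *external information cost* of a two-party protocol is the mutual information between the inputs and the transcript, maximized over input distributions. Let $\mathrm{IC}(\alpha)$ be its infimum over protocols with risk at most $\alpha$.

**Theorem 6.** *For every two-party problem,*

$$\mathrm{IC}(\alpha)\le\varepsilon^2N_\varepsilon(\alpha)\qquad\text{and}\qquad\Gamma(\alpha+\gamma)\le C\,\mathrm{IC}(\alpha)/\gamma .$$

Together with the first inequality of Corollary 5, this closes a cycle. With a constant slack in the risk, the fully interactive sample complexity is $\Theta(1+\mathrm{IC}/\varepsilon^2)$, with no logarithmic loss. On these problems, the gap between sequential and full interaction is precisely the gap between communication and external information.

The first inequality is in the spirit of McGregor et al. (2010). The second adapts the relation between information and energy found by Braverman and Mao (2015).

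## 4 Generalizations to Approximate Differential Privacy

A protocol is *$(\varepsilon,\delta)$-locally private* if $\Pr(E)\le e^\varepsilon\Pr'(E)+\delta$ for every set $E$ of transcripts, whenever $\Pr$ and $\Pr'$ come from inputs that differ in one datum.

**Theorem 7.** *Let $\varepsilon\le1/3$. Every $(\varepsilon,\delta)$-locally private protocol with $n$ users is simulated on $\mathcal P$, with error $\gamma+3n\delta/\varepsilon$, by a Gaussian protocol with budget $C\varepsilon^2(n+\Lambda)\Lambda^3$, where $\Lambda=\log(2n\kappa/\gamma)$.*

The halfspace staircase, which has $\delta=0$, thus remains nearly optimal when $\delta\ll\varepsilon/n$. Conversions from approximate to pure local privacy in this range go back to Bun, Nelson and Stemmer (2018) and Cheu et al. (2019).

## 5 Discussion

We have shown that, for $\varepsilon\le1$, one Gaussian model describes what locally private protocols can learn. Three questions remain.

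**The logarithmic factors.** We do not know whether some dependence on $\Lambda$ is necessary in Theorem 1. It is polylogarithmic in $n$ whenever the alphabet, the family, or the communication per user has polynomial size. If all three are exponentially large, the loss can be polynomial.

**The low privacy regime.** When $\varepsilon$ is large, one user can reveal many bits, and our results do not apply. It would be interesting to find a canonical model for that regime.

**Rounds and computation.** Our simulations control the number of users. They may increase the number of rounds, and we make no claim about running time.

## 6 Proof of Theorems 1 and 2

We condition on the public coins throughout. We begin with three lemmas, whose proofs are in Sections 6.4 to 6.6.

Consider signs $\xi_1,\dots,\xi_H\in\{\pm1\}$, and a user $i_t$ determined by $\xi_1,\dots,\xi_{t-1}$. A *user martingale of radius $b$* is a family of vectors $m_{i,t}$ in a Hilbert space such that

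$$m_{i,0}=0,\qquad \|m_{i,t}\|\le b,\qquad m_{i,t}=m_{i,t-1}+\xi_td_t\,\mathbf 1\{i=i_t\},$$

where $d_t$ is determined by $\xi_1,\dots,\xi_{t-1}$.

**Lemma 8 (normal form).** *Let $h,\gamma_0>0$. For every $\varepsilon$-locally private protocol there are a horizon $H$, users $i_t$ and functions $g_t:\mathcal X\to\mathbb R$, with $(i_t,g_t)$ determined by $\xi_1,\dots,\xi_{t-1}$, such that the following holds. Put*

$$q_{i,0}=1,\qquad q_{i,t}=q_{i,t-1}+\xi_tg_t\,\mathbf 1\{i=i_t\},\qquad M_{i,t}=\langle q_{i,t},P\rangle .$$

*(a) We have $e^{-\varepsilon}\le q_{i,t}\le e^{\varepsilon}$ and $\|g_t\|_\infty\le h$.*

*(b) For every $P$, under the law $\mathbb P_P(\xi)=2^{-H}\prod_iM_{i,H}$, a fixed function of $\xi$ is within total variation $\gamma_0$ of the transcript.*

*(c) If $T<\infty$, there is a user martingale of radius $3\varepsilon\sqrt T$ with $\|q_{i,t}-q_{i,s}\|_\infty\le\sqrt T\,\|m_{i,t}-m_{i,s}\|$ for all $i,s,t$.*

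Only one factor of $\prod_iM_{i,t}$ moves at each step. The product is therefore a martingale under fair signs, and $\mathbb P_P$ is a probability law. By (a), we also have $|q_{i,t}-1|\le2\varepsilon$.

**Lemma 9 (energy).** *Let $m$ be a user martingale of radius $b$. For each $i$, let $0=\tau_{i,0}\le\tau_{i,1}\le\cdots$ be stopping times that eventually equal $H$. Put $S=\sum_{i,j}\|m_{i,\tau_{i,j+1}}-m_{i,\tau_{i,j}}\|^2$. Under $\mathbb P_P$,*

$$\mathbb E\,e^{S/(8b^2)}\le e^{2n},\qquad\text{and hence}\qquad\mathbb E\,S\le16nb^2 .$$

**Lemma 10 (comparison).** *Let $\mathbb A$ and $\mathbb B$ be two laws of a sequence of bounded length. Let $k_s\in[0,\infty]$ be the Kullback–Leibler divergence of the conditional law of term $s$ under $\mathbb A$ from that under $\mathbb B$, given the past. For every $\lambda>0$,*

$$\|\mathbb A-\mathbb B\|_{\rm TV}\le\mathbb A\Big(\sum_sk_s>2\lambda^2\Big)+\lambda .$$

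### 6.1 The simulator

The simulator has parameters $\rho$, $\sigma$ and $B$, which we choose in Section 6.3.

Write $\|g\|_{\mathcal P}=\sup_{P\in\mathcal P}|\langle g,P\rangle|$. Put $\tau_{i,0}=0$, and let $\tau_{i,j+1}$ be the first time $t>\tau_{i,j}$ with

$$\|q_{i,t}-q_{i,\tau_{i,j}}\|_{\mathcal P}>\rho .$$

We call this time *checkpoint $j+1$* of user $i$. If there is no such time, we put $\tau_{i,j+1}=H$ and no checkpoint occurs. These times depend on $\xi$ alone. Write $q_i^j=q_{i,\tau_{i,j}}$ and $M_i^j=M_{i,\tau_{i,j}}$.

For $j\ge1$, the *parent* $j^-$ is obtained by deleting the lowest nonzero binary digit of $j$. The simulator keeps numbers $u_{i,j}>0$, which stand in for the unknown $M_i^j$. It starts with $u_{i,0}=1$ and performs the following for $t=1,\dots,H$.

1. **Message step.** Let $i=i_t$, and let $j$ be her latest checkpoint, or $0$ if she has none. Query $\sqrt{\pi/2}\,g_t/u_{i,j}$, and let $\xi_t$ be the sign of the answer.

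2. **Update step.** If $t$ is a new checkpoint $j$ of user $i$, query $(q_i^j-q_i^{j^-})/\sigma$ and call the answer $Y$. Draw independent standard normals $Z',Z''$, and put
$$u_{i,j}=\big\|\big(u_{i,j^-}+\sigma Y,\ \sigma Z',\ \sigma Z''\big)\big\|_2 .$$

To enforce (1), each intended query $f$ is replaced by a *capped* query $\tilde f$. This equals $f$, except that it vanishes at every $x$ where the squares of the intended queries, up to and including $f$, sum to more than $B$. At the end, the simulator outputs the function of $\xi$ given by Lemma 8(b).

### 6.2 An exact process

Fix $P\in\mathcal P$. We compare the simulator with an *exact process* for $(\xi,u)$, which is allowed to know $P$.

Let $A>0$ satisfy $\sigma A\le1/20$, and assume $h\le1/20$. Let $V_{i,j}$ be independent standard normal vectors in $\mathbb R^3$, conditioned on $\|V_{i,j}\|_2\le A$. Define the *offset* $w_{i,j}=u_{i,j}-M_i^j$, so that $w_{i,0}=0$.

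In a message step, the exact process draws $\xi_t$ with mean

$$\theta_t=\frac{\langle g_t,P\rangle}{u_{i,j}+M_{i,t-1}-M_i^j}. \tag{3}$$

In an update step it puts $a=u_{i,j^-}+M_i^j-M_i^{j^-}$, which equals $M_i^j+w_{i,j^-}$, and sets

$$u_{i,j}=\begin{cases}\|(a,0,0)+\sigma V_{i,j}\|_2&\text{if }|w_{i,j^-}|\le1/20,\\ a&\text{otherwise.}\end{cases} \tag{4}$$

The offset changes by at most $1/20$ in the first case and not at all in the second. Hence $|w_{i,j}|\le1/10$ always. Since $e^{-1}-1/10>1/4$, the numbers $u_{i,j}$, $a$ and the denominator in (3) all exceed $1/4$. In particular, $|\theta_t|\le4h<1$.

The function $y\mapsto1/\|y\|_2$ is harmonic on $\mathbb R^3\setminus\{0\}$. The vector $\sigma V_{i,j}$ is rotationally invariant and shorter than $a$. By the mean value property, the rule (4) satisfies

$$\mathbb E\,[1/u_{i,j}]=1/a \tag{5}$$

in both cases, given its inputs. This is the reason for using three dimensions.

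**Lemma 11 (exactness).** *In the exact process, $\xi$ has law $\mathbb P_P$.*

*Proof.* By (3),

$$1+\xi_t\theta_t=\frac{u_{i,j}+M_{i,t}-M_i^j}{u_{i,j}+M_{i,t-1}-M_i^j}.$$

Over the messages of user $i$ between $\tau_{i,j}$ and $\tau_{i,j+1}$, these factors telescope to $1+(M_i^{j+1}-M_i^j)/u_{i,j}$.

Fix a sequence $\xi$. This fixes all the checkpoints and all the $M_i^j$. Integrating the $u$'s out of the joint law shows that $\xi$ has probability

$$2^{-H}\prod_i\ \mathbb E\prod_{j\ge0}\Big(1+\frac{M_i^{j+1}-M_i^j}{u_{i,j}}\Big). \tag{6}$$

In this expectation the $M_i^j$ are constants, and $(u_{i,j})_j$ is the Markov chain with transitions (4), indexed by the tree of parents. We extend the chain by (4) to the checkpoints that do not occur. Their factors equal $1$.

Drop the index $i$. We claim that whenever $2^\ell$ divides $j$,

$$\mathbb E\Bigg[\prod_{r=j}^{j+2^\ell-1}\Big(1+\frac{M^{r+1}-M^r}{u_r}\Big)\ \Bigg|\ u_j\Bigg]=1+\frac{M^{j+2^\ell}-M^j}{u_j}. \tag{7}$$

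This is clear for $\ell=0$. Suppose it holds for $\ell$. Let $2^{\ell+1}$ divide $j$, and put $j'=j+2^\ell$, so that $j$ is the parent of $j'$. Write $\Delta_1=M^{j'}-M^j$ and $\Delta_2=M^{j'+2^\ell}-M^{j'}$.

The indices in $[j',j'+2^\ell)$ form the subtree of $j'$. The indices in $(j,j')$ lie in other subtrees below $j$. The two halves of the product are therefore independent given $u_j$. By the induction hypothesis and (5), their product has conditional expectation

$$\Big(1+\frac{\Delta_1}{u_j}\Big)\Big(1+\frac{\Delta_2}{u_j+\Delta_1}\Big)=1+\frac{\Delta_1+\Delta_2}{u_j}.$$

This proves (7). Taking $j=0$ and $\ell$ large, and using $u_0=M^0=1$, we find that the expectation in (6) equals $M_{i,H}$. ∎

### 6.3 The error of the simulator

All probabilities in this section refer to the exact process. By Lemma 11, we may apply Lemma 9 to functions of $\xi$.

**Parameters.** Let $K=\min\{\kappa,T\}$, and let $c>0$ be a small universal constant, fixed in Step 4. Put

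$$h=\rho=\sqrt{c\gamma^3/n},\qquad\gamma_0=\gamma/5 .$$

Let $L$ be the least integer with $2^L\ge720nK^2/(\gamma\rho^2)$, so that $L=O(\Lambda)$.

Let $\beta=-\log\Pr(\|Z\|_2\le A)$, where $Z$ is standard normal in $\mathbb R^3$. Take $A^2=C_1\Lambda$, with $C_1$ so large that $2^L\beta\le c\gamma^3$. Then take $\sigma^{-2}=C_2\Lambda^2$, with $C_2$ so large that

$$\sigma A\le\frac1{20},\qquad 2L\sigma^2A^2\le\frac1{40},\qquad 4n2^Le^{-1/(3200L\sigma^2)}\le\frac\gamma5. \tag{8}$$

**Step 1: there are few checkpoints.** Let $J$ be the total number of checkpoints.

If $\bar P$ attains $\kappa$, the Cauchy–Schwarz inequality gives $\|g\|_{\mathcal P}^2\le\kappa\|g\|_{L^2(\bar P)}^2$. Applying Lemma 9 to $q_i-1\in L^2(\bar P)$, with $b=2\varepsilon$, gives $\mathbb EJ\le64\kappa n\varepsilon^2/\rho^2$. If $T<\infty$, applying it to the martingale of Lemma 8(c) gives $\mathbb EJ\le144T^2n\varepsilon^2/\rho^2$.

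Hence $\mathbb EJ\le144nK^2/\rho^2$, and $\Pr(J\ge2^L)\le\gamma/5$.

**Step 2: the offsets stay small.** Let $V_{i,j}^{(1)}$ be the first coordinate of $V_{i,j}$. In the first case of (4) we have $a+\sigma V^{(1)}_{i,j}>1/4$. The inequality $\sqrt{s^2+r}\le s+r/(2s)$ then gives

$$0\le w_{i,j}-w_{i,j^-}-\sigma V^{(1)}_{i,j}\le2\sigma^2A^2. \tag{9}$$

The path from $0$ to an index $j<2^L$ has at most $L$ edges. The vectors $V$ along it have joint density at most $e^{L\beta}\le2$ with respect to independent standard normals. So the sum of the terms $\sigma V^{(1)}$ along the path exceeds $1/40$ in absolute value with probability at most $4e^{-1/(3200L\sigma^2)}$.

By (8), with probability at least $1-\gamma/5$ this happens for no $i$ and no $j<2^L$. In that case, (8), (9) and induction along paths give $|w_{i,j}|\le1/20$ at all these checkpoints.

Let $\mathcal E$ be the event that $J<2^L$ and that every offset is at most $1/20$ in absolute value. We have shown that $\Pr(\mathcal E)\ge1-2\gamma/5$.

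**Step 3: capping removes little.** For each symbol $x$, define

$$Q(x)=\sum_tg_t(x)^2,\qquad S_\ell(x)=\sum_{i}\sum_{r\ge0}\big(q_i^{(r+1)2^\ell}(x)-q_i^{r2^\ell}(x)\big)^2 .$$

Since $u_{i,j}>1/4$, the intended message queries cost $x$ at most $8\pi Q(x)$ in total. An update at a checkpoint $j$ with $j-j^-=2^\ell$ costs $\sigma^{-2}$ times one term of $S_\ell(x)$, and different updates use different terms. On $\mathcal E$, the total intended cost of $x$ is therefore at most

$$D(x)=8\pi Q(x)+\sigma^{-2}\sum_{\ell<L}S_\ell(x).$$

Put $W=8\pi+L\sigma^{-2}=O(\Lambda^3)$. Lemma 9, with $m_i=q_i(x)-1$ and $b=2\varepsilon$, applies to $Q(x)$ and to each $S_\ell(x)$. Since $D(x)/W$ is a convex combination of these,

$$\mathbb E\exp\big(D(x)/(32\varepsilon^2W)\big)\le e^{2n}.$$

Let $B=32\varepsilon^2Ws$ with $s\ge1$. For $v>s$ we have $v\le e^{v-s/2}$, and so

$$\mathbb E\big[D(x)\mathbf 1\{D(x)>B\}\big]\le32\varepsilon^2We^{2n-s/2}. \tag{10}$$

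Take $s=4n+C_3\Lambda$, with $C_3$ so large that the right side is at most $c\gamma^3$. Then $B\le C\varepsilon^2(n+\Lambda)\Lambda^3$, as required. By Jensen's inequality, on $\mathcal E$,

$$\sum_{\text{queries }f}\langle f-\tilde f,P\rangle^2\le\sum_xP(x)D(x)\mathbf 1\{D(x)>B\}. \tag{11}$$

**Step 4: the two processes are close.** We bound the conditional divergences of the exact process from the simulator, along a history in $\mathcal E$. In both processes the next step depends only on the past values of $\xi$ and $u$.

Consider a message step with intended query $f$. The simulator's sign has mean $\theta'_t=\psi(\langle\tilde f,P\rangle)$, and $|\theta'_t|\le1/2$. We use three facts:

- $|\psi'|\le1$;
- $|\psi(y)-\sqrt{2/\pi}\,y|\le|y|^3$;
- $|M_{i,t-1}-M_i^j|\le\rho$, since no later checkpoint has occurred.

Comparing with (3), these give

$$|\theta_t-\theta'_t|\le C(\rho+h^2)\,|\langle g_t,P\rangle|+|\langle f-\tilde f,P\rangle| .$$

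The divergence between the two signs is at most $(\theta_t-\theta_t')^2/(1-\theta_t'^2)$. Since $h\le\rho$, it is at most

$$C\rho^2\langle g_t,P\rangle^2+C\langle f-\tilde f,P\rangle^2. \tag{12}$$

Now consider an update step, and put $\zeta=\langle f-\tilde f,P\rangle$. The simulator produces $\|(a,0,0)+\sigma U\|_2$, where $U$ is normal with mean $(-\zeta,0,0)$ and identity covariance. The exact process produces the same function of $V_{i,j}$. Since $V_{i,j}$ has mean zero, the divergence of its law from that of $U$ equals $\beta+\zeta^2/2$. By data processing, this bounds the divergence of the step.

Summing over the steps and using (11), the total divergence on $\mathcal E$ is at most

$$2^L\beta+C\rho^2\sum_t\langle g_t,P\rangle^2+C\sum_xP(x)D(x)\mathbf 1\{D(x)>B\}. \tag{13}$$

Lemma 9, applied to $M_i-1$, gives $\mathbb E\sum_t\langle g_t,P\rangle^2\le64n\varepsilon^2$. So (13) has expectation at most $Cc\gamma^3$, where $C$ does not depend on $c$. Choose $c$ so small that, by Markov's inequality, (13) exceeds $2(\gamma/5)^2$ with probability at most $\gamma/5$.

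Lemma 10, with $\lambda=\gamma/5$, now shows that the two processes are within $4\gamma/5$ in total variation. Lemmas 11 and 8(b) complete the proof of Theorem 1.

**The high privacy regime.** For Theorem 2, let $\mathcal P$ contain all distributions, and take $\rho=2\varepsilon$, $h=\varepsilon/20$ and $\gamma_0=\varepsilon$. No checkpoint occurs, so the simulator performs only message steps, with $u_{i,0}=1$.

Step 3 applies with $D=8\pi Q$, $W=8\pi$ and $s=6n$. This gives $B=Cn\varepsilon^2$, and the right side of (10) is at most $C\varepsilon^2$. By (11), (12) and the chain rule, the divergence between the two processes is at most $C(n\varepsilon^4+\varepsilon^2)$. Pinsker's inequality proves Theorem 2. ∎

### 6.4 Proof of Lemma 8

Fix $x_0\in\mathcal X$, and let $R$ be the law of the protocol when every user holds $x_0$. Delete the nodes that $R$ never reaches. By privacy, no input reaches them. Skip any node that is left with one child.

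Under inputs $x_1,\dots,x_n$, the probability of reaching a node $v$ is a product with one factor for each user. It can therefore be written as

$$R(v)\prod_iq_i(v,x_i),\qquad q_i(v,x_0)=1 .$$

Comparing inputs that differ only at user $i$ gives $e^{-\varepsilon}\le q_i(v,x)\le e^\varepsilon$.

Suppose user $i$ speaks at $v$. Let $r\in(0,1)$ be the probability under $R$ of moving to the child $v1$. Then $q_i(v)=rq_i(v1)+(1-r)q_i(v0)$, and the other users' factors do not change. We replace this bit by a walk that starts at $z=r$ and moves by

$$z\mapsto z+\xi\min\{z,1-z,h/3\}$$

until it reaches $0$ or $1$. During the walk we put $q_i=zq_i(v1)+(1-z)q_i(v0)$. When it ends, we move to the corresponding child. After reaching a leaf we put $g_t=0$. Convexity and the bound $e-e^{-1}<3$ give (a).

Under fair signs, each walk ends almost surely, and it ends at $1$ with probability $r$. So the probability of reaching a leaf $v$ by time $H$ increases to $R(v)$ as $H\to\infty$. Under $\mathbb P_P$, this probability is multiplied by $\prod_i\langle q_i(v),P\rangle$, which is at most $e^n$. It therefore converges, uniformly in $P$, to the probability of $v$ in the original protocol. A large $H$ gives (b).

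For (c), let $m_i\in\mathbb R^T$ have one coordinate for each bit that user $i$ sends. This coordinate is zero before the corresponding walk, equals $(z-r)\|q_i(v1)-q_i(v0)\|_\infty$ during it, and is constant afterwards. Each coordinate has absolute value at most $e^\varepsilon-e^{-\varepsilon}\le3\varepsilon$. Moreover,

$$\|q_{i,t}-q_{i,s}\|_\infty\le\|m_{i,t}-m_{i,s}\|_1\le\sqrt T\,\|m_{i,t}-m_{i,s}\|_2 .\qquad ∎$$

### 6.5 Proof of Lemma 9

Let $\bar m_t$ be the value of $m_{i_t}$ at the last of her stopping times strictly before $t$. It is determined by $\xi_1,\dots,\xi_{t-1}$. Expanding squared norms gives

$$S=\sum_i\|m_{i,H}\|^2-2\sum_t\xi_t\langle\bar m_t,d_t\rangle\le nb^2+\sum_t\xi_t\alpha_t,$$

where $\alpha_t=-2\langle\bar m_t,d_t\rangle$ satisfies $|\alpha_t|\le2b\|d_t\|$.

Let $\mathbb E_0$ denote expectation under fair signs, and put $Q=\sum_t\|d_t\|^2$. Since $\cosh y\le e^{y^2/2}$, for every $\lambda$ we have

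$$\mathbb E_0\exp\Big(\lambda\sum_t\xi_t\alpha_t-\frac{\lambda^2}2\sum_t\alpha_t^2\Big)\le1 .$$

Taking $\lambda=1/(4b^2)$ gives

$$\mathbb E_0\exp\Big(\frac S{4b^2}-\frac Q{8b^2}\Big)\le e^{n/4}. \tag{14}$$

For the stopping times $\tau_{i,j}=\min\{j,H\}$ we have $S=Q$, so (14) gives $\mathbb E_0e^{Q/(8b^2)}\le e^{n/4}$. Combining this with (14) by the Cauchy–Schwarz inequality yields $\mathbb E_0e^{S/(8b^2)}\le e^{n/4}$ in general.

The density of $\mathbb P_P$ with respect to fair signs is at most $e^n$, which proves the first claim. The second follows by Jensen's inequality. ∎

### 6.6 Proof of Lemma 10

Let $\mathbb A'$ use the conditional law of $\mathbb A$ at step $s$ as long as $k_1+\dots+k_s\le2\lambda^2$, and that of $\mathbb B$ from then on. We can couple $\mathbb A$ and $\mathbb A'$ so that they agree unless this threshold is crossed. By the chain rule, the divergence of $\mathbb A'$ from $\mathbb B$ is at most $2\lambda^2$. Pinsker's inequality gives $\|\mathbb A'-\mathbb B\|_{\rm TV}\le\lambda$. ∎

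## 7 Proof of Theorem 3

Condition on the coins, and pad the Gaussian protocol with zero queries so that it makes exactly $H$. By (1), $\sum_ta_t(x)^2\le\bar v$ for every $x$, where $\bar v=\pi B/(2n\eta^2)<1$.

### 7.1 Privacy

For $v<1$, let $F(z,v)=\psi(z/\sqrt{1-v})$. This is the mean of $\mathrm{sign}(z+\sqrt{1-v}\,Z)$ for a standard normal $Z$. Hence averaging $q_{i,t}(x)$ over a standard normal $y_{i,t}$ gives $q_{i,t-1}(x)$, and the users' rules are probability densities.

These densities telescope. Under inputs $x_1,\dots,x_n$, the transcript has density $\prod_iq_{i,H}(x_i)$ with respect to independent standard normals. Changing one input changes it by a factor of at most $(1+\eta)/(1-\eta)=e^\varepsilon$.

### 7.2 Accuracy

We embed the protocol in continuous time. Under a reference law $R$, let $Y_1,\dots,Y_n$ be independent Brownian motions on $[0,H]$, whose unit increments are the $y_{i,t}$. For $s\in(t-1,t]$, put $a(s,x)=a_t(x)$ and $f(s,x)=f_t(x)$. Define

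$$Z_i(s,x)=\int_0^sa(r,x)\,dY_i(r),\qquad v(s,x)=\int_0^sa(r,x)^2\,dr,$$

$$q_i=1+\eta F(Z_i,v),\qquad G_i=\partial_zF(Z_i,v),\qquad M_i=\langle q_i,P\rangle .$$

Both $F$ and $\partial_zF$ are annihilated by $\partial_v+\frac12\partial_z^2$. By Itô's formula, $dq_i=\eta\,aG_i\,dY_i$, and $G_i(\cdot,x)$ is a bounded martingale driven by $Y_i$. With $G_0=\sqrt{2/\pi}$, we have

$$G_i(0,x)=G_0,\qquad 0\le G_i\le G_0/\sqrt{1-v},\qquad M_i\ge1-\eta .$$

The $M_i$ are driven by independent Brownian motions, so their product is a martingale. Let $\mathbb P$ have density $\prod_iM_i(H)$ with respect to $R$. Under $\mathbb P$, the increments $y_{i,t}$ have the law of the transcript.

By Girsanov's theorem, $Y_i$ has drift $\eta\langle aG_i,P\rangle/M_i$ under $\mathbb P$. So $\bar Y=n^{-1/2}\sum_iY_i$ is a Brownian motion with drift

$$\eta\sqrt n\,\langle a\bar G,P\rangle,\qquad\text{where }\ \bar G=\frac1n\sum_i\frac{G_i}{M_i}.$$

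The Gaussian protocol calls for the drift $\langle f,P\rangle=\eta\sqrt n\,\langle aG_0,P\rangle$. Let $\mathbb P'$ be obtained from $\mathbb P$ by the Girsanov transformation that gives $\bar Y$ this drift. All drifts are bounded. Under $\mathbb P'$, the unit increments of $\bar Y$ are distributed exactly as the answers of the Gaussian protocol. By Jensen's inequality,

$$D_{\rm kl}(\mathbb P\,\|\,\mathbb P')\le\frac{n\eta^2}2\sum_xP(x)\ \mathbb E_{\mathbb P}\int_0^Ha(s,x)^2\big(\bar G(s,x)-G_0\big)^2ds. \tag{15}$$

Fix $x$. The process $G_i/M_i$ is a $\mathbb P$-martingale, because $G_i\prod_{j\ne i}M_j$ is an $R$-martingale. For the same reason, $(G_i/M_i)(G_j/M_j)$ is a $\mathbb P$-martingale when $i\ne j$. The terms of $\bar G$ therefore have mean $G_0$ and are uncorrelated at every stopping time.

For $0\le u<1$, let $\tau_u$ be the first time at which $v(\cdot,x)$ reaches $u$, or $H$ if it never does. At this time, $0\le G_i/M_i\le G_0/((1-\eta)\sqrt{1-u})$. Hence

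$$\mathbb E_{\mathbb P}\big(\bar G(\tau_u,x)-G_0\big)^2\le\frac1{n^2}\sum_i\mathbb E_{\mathbb P}\Big(\frac{G_i}{M_i}\Big)^2\le\frac{G_0^2}{n(1-\eta)\sqrt{1-u}} .$$

After the change of variable $u=v(s,x)$, the integral in (15) is at most $\int_0^1(\bar G(\tau_u,x)-G_0)^2du$. It follows that

$$D_{\rm kl}(\mathbb P\,\|\,\mathbb P')\le\frac{2\eta^2}{\pi(1-\eta)} .$$

We have $0.46\,\varepsilon\le\eta\le\min\{\varepsilon/2,\,0.47\}$. Pinsker's inequality bounds the error by $0.4\,\varepsilon$, and the least admissible $n$ is at most $1+8B/\varepsilon^2$.

### 7.3 Finite messages

Partition $\mathbb R$ into finitely many intervals. Each user keeps $y_{i,t}$ to herself and announces only its interval. Using public coins, the analyst redraws a value $y'_{i,t}$ from the standard normal law conditioned on that interval. She runs the Gaussian protocol on $y'$ in place of $y$.

The argument of Section 7.1 shows that this protocol would be private even if $y$ were published. Under $R$, the array $y'$ is again standard normal. Its density under $P$ is the conditional expectation under $R$, given $y'$, of $\prod_i\langle q_{i,H},P\rangle$, evaluated at the messages $y$ and the queries determined by $y'$.

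For fixed queries, this product is a bounded Lipschitz function of $y$, with constants that depend only on $n$, $H$ and $\bar v$. As the partition is refined, $y-y'\to0$ in probability. The density of $y'$ therefore converges in $L^1$, uniformly in $P$, to that of the unrounded transcript. A fine enough partition adds at most $0.1\,\varepsilon$ to the error. ∎

## 8 Proofs for Information Complexity and Approximate Privacy

### 8.1 Proof of Theorem 6

Take a private protocol with $n$ users. Alice and Bob use public coins to assign each user to one of them at random, and each plays the assigned users with her or his own input. The output has the correct law.

Fix the coins, and use the notation of Section 6.4. The divergence of the transcript from $R$ is $\sum_i\mathbb E\log q_i$, where $q_i$ is evaluated at the final leaf and the input of user $i$. We have $\mathbb E[1/q_i]=1$, because $1/q_i$ is the likelihood ratio for replacing that input by $x_0$. Hence

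$$\mathbb E\log q_i=\mathbb E\big[\log q_i+1/q_i-1\big]\le\max_{|s|\le\varepsilon}\,(s+e^{-s}-1)\le\varepsilon^2 .$$

Mutual information is at most the largest divergence from any fixed law. This proves the first inequality.

For the second, take a two-party protocol with external information cost at most $I>0$. We use the following standard fact (Gallager, 1968, Theorem 4.5.1). For a channel with finitely many inputs, the output law of a capacity-achieving input distribution has divergence at most the capacity from the output law of every input. This gives a law $R$ on transcripts whose divergence from the transcript of each pair $(a,b)$ is at most $I$. The public coins have their usual law under $R$.

At a node, let $r$ be the probability of the bit $1$ under $R$, and let $p$ be its probability under the speaker's input. If $r\in\{0,1\}$, then $p=r$ for every input that reaches the node, and there is nothing to simulate. Otherwise, fix a small $h>0$, start at $z=r$, and move by $z\mapsto z+\xi h\min\{z,1-z\}$. Put

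$$\lambda(z)=z\,\frac pr+(1-z)\,\frac{1-p}{1-r},$$

and give $\xi$ the mean $\theta=h\min\{z,1-z\}\,\lambda'(z)/\lambda(z)$. Then $|\theta|\le h$, and the signs have density $\lambda(z)$ with respect to fair signs.

Under fair signs the walk converges to $0$ or $1$, and it converges to $1$ with probability $r$. Under the biased signs it therefore converges to $1$ with probability $r\lambda(1)=p$. By convexity, the divergence of the biased signs from fair signs is at most that of $\mathrm{Bernoulli}(p)$ from $\mathrm{Bernoulli}(r)$. By the chain rule and Pinsker's inequality, it is at least $\frac12\mathbb E\sum\theta^2$.

Stop each walk after sufficiently many steps, and round $z$ to the nearer endpoint. This changes the law of the transcript arbitrarily little. Summing over the nodes, we can ensure that $\mathbb E\sum_t\theta_t^2\le3I$ for every input pair.

To produce $\xi_t$, query the function that equals $\sqrt{2\pi}\,\theta_t(x)$ on the speaker's possible inputs $x$ and vanishes elsewhere. The answer has mean $\sqrt{\pi/2}\,\theta_t$, so its sign has mean $\theta_t+O(h^2|\theta_t|)$. The resulting divergences sum to $O(h^4I)$ in expectation.

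Cap the queries as in Section 6.1, at $B=24\pi I/\gamma$. The symbols $a$ and $b$ together have intended cost $2\pi\sum_t\theta_t^2$. By Markov's inequality, capping affects them with probability at most $\gamma/4$. For small $h$, Lemma 10 bounds the total error by $\gamma$. ∎

### 8.2 Proof of Theorem 7

The proof of Theorem 1 with $K=\kappa$ uses only parts (a) and (b) of Lemma 8. We establish them with $3\varepsilon$ in place of $\varepsilon$, and with an additional error of $3n\delta/\varepsilon$ on average over the coins.

First flip each bit with a very small probability, so that every transcript has positive probability under every input. This changes the transcript law, and hence $\delta$, by an arbitrarily small amount, which we absorb into $\gamma_0$.

Next construct the walks of Section 6.4, with steps so short that $\|g_t\|_\infty\le\min\{h,\varepsilon/3\}$. Given the original transcript, the law of the signs does not depend on the inputs. The sequence of signs is therefore still $(\varepsilon,\delta)$-private.

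Now freeze $q_i(x)$ as soon as it leaves $[e^{-2\varepsilon},e^{2\varepsilon}]$, by setting $g_t(x)=0$ in all later steps of user $i$. The frozen functions stay in $[e^{-3\varepsilon},e^{3\varepsilon}]$, which gives (a). For fixed inputs, the frozen and unfrozen processes can be coupled to agree until some $q_i(x_i)$ leaves the interval.

Let $\Pr$ be the unfrozen law under these inputs, and let $\Pr'$ be the law with $x_i$ replaced by $x_0$. Their likelihood ratio at time $t$ is $q_{i,t}(x_i)$. Let $E^+$ and $E^-$ be the events that it first leaves the interval at the top and at the bottom. Privacy gives

$$\Pr(E^+)\le e^\varepsilon\,{\Pr}'(E^+)+\delta\le e^{-\varepsilon}\Pr(E^+)+\delta,$$

$$\Pr(E^-)\le e^{-2\varepsilon}\,{\Pr}'(E^-)\le e^{-\varepsilon}\Pr(E^-)+\delta .$$

Some user is therefore frozen with probability at most $2n\delta/(1-e^{-\varepsilon})\le3n\delta/\varepsilon$. Averaging over the inputs and truncating at a large horizon gives (b). ∎
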